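\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{bm}
\usepackage[left=25mm, right=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
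\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}

\title{Mordell--Weil Ranks of Curves over \(\C(t)\)\\ with Prescribed Monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
It is not known whether the Mordell--Weil ranks of Jacobians of curves of genus \(g\) over \(\C(t)\) are bounded. For curves defined by a Laurent polynomial \(f(x,y,t)\) with an arbitrary set of monomials and generic coefficients, we prove that the rank is at most an absolute constant times \(g\). In genus one the maximal rank is \(68\), and it is \(56\) for nonconstant \(j\)-invariant, which extends a theorem of Heijne from four monomials to any number.
\end{abstract}

\section{Introduction}

Let \(C\) be a smooth projective curve of genus \(g\geq1\) over \(K=\C(t)\), and let \(J\) be its Jacobian. By the Lang--N\'eron theorem, the quotient of \(J(K)\) by the points of its \(K/\C\)-trace is finitely generated. Whether its rank is bounded in terms of \(g\) is an open problem, already for \(g=1\) \cite[Question~14.3]{SS}. Hodge theory bounds the rank by the degree of the conductor, but this degree grows with the degree of the equation in \(t\).

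The classical examples of large rank have equations with few monomials. Shioda \cite{Sh86} gave an algorithm for the Picard number of a Delsarte surface, that is, a surface defined by four monomials. The curves
\begin{equation}\label{eq:delsarte}
  y^2=x^3+t^{840}x+1,\qquad y^2=x^3+t^{360}+1
\end{equation}
have ranks \(56\) and \(68\) \cite{Sh86,St,Sh92}. Heijne \cite{He} divided all genus one curves with four monomials into \(42\) families and showed that these two values are the maxima for nonconstant and for constant \(j\)-invariant. Large ranks also occur with more monomials \cite{CMT,Ku}. For example, consider Kuwata's curve
\begin{equation}\label{eq:kuwata}
  y^2=x^3+\lambda_1x+\lambda_2+t^n+t^{-n}.
\end{equation}
For generic \(\lambda_1,\lambda_2\) its rank is \(40\) whenever \(60\) divides \(n\) (Example~\ref{ex:kuwata}). Shioda's algorithm depends on a covering by a Fermat surface and does not apply to such equations. This raises the question of how large the rank can be when the set of monomials is arbitrary.

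We answer this question for generic coefficients. Let \(A\subset\Z^3\) be any finite set, and let \(C\) be the curve over \(K\) defined by
\begin{equation}\label{eq:f}
  f=\sum_{\bm a\in A}\lambda_{\bm a}\,x^{a_1}y^{a_2}t^{a_3}=0,
\end{equation}
where the \(\lambda_{\bm a}\in\C\) are algebraically independent over \(\Q\). Assume that \(C\) has genus \(g\geq1\), and write \(r(A)\) for the Mordell--Weil rank of \(J\). Our main result (Theorem~\ref{thm:main}) is that
\[
  r(A)\leq \kappa g
\]
for an absolute constant \(\kappa\). The bound depends neither on the number of monomials nor on their degrees, and linear growth in \(g\) is best possible. In positive characteristic there is no such bound, even for four monomials \cite{Ul}.

More precisely, a finite abelian group \(G\) acts on the surface \(f=0\), and the eigenspaces of \(G\) in the pure part of its second cohomology are irreducible local systems on the space of coefficients. It follows that, apart from sections at infinity, a character of \(G\) contributes to the rank only if it satisfies two conditions. The lattice cosets attached to its Galois conjugates must all miss the interior of the Newton polytope, and the projection of one of them must meet the interior of the Newton polygon of \(C\). We bound the contribution of these characters by the area of the polygon, using the equidistribution of Galois orbits of torsion points.

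In genus one we determine the maximum exactly (Theorem~\ref{thm:genus-one}). We have
\[
  r(A)\leq 68,\qquad\text{and}\qquad r(A)\leq56\ \text{ if } j(J)\neq0,
\]
with equality for the curves \eqref{eq:delsarte}. Moreover, \(r(A)\leq 54\) unless \(J\) has a Weierstrass equation with four terms. The assumption on the coefficients cannot be removed from these bounds. Lee and Zhang \cite{LZ} have recently constructed an elliptic curve of rank \(76\), and rank \(64\) with nonconstant \(j\)-invariant is announced in \cite{D64}. The boundedness problem for special coefficients remains open.

Our work is closest to \cite{He}, whose results we use for the Weierstrass equations with four terms. Detecting algebraic classes through the Galois conjugates of a character goes back to Shioda \cite{Sh86} and Stiller \cite{St}. Bounds in the towers \(\C(t^{1/n})\) for other special classes of curves are proved in \cite{Fa,Be,UZ}, and a Noether--Lefschetz theorem for complete linear systems on toric threefolds is proved in \cite{BG}.

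Section~2 collects the facts we need about fibered surfaces and hypersurfaces in tori. Section~3 restricts the characters that occur in the Mordell--Weil group and derives the main theorem from an inequality for lattice polytopes. That inequality is proved in Section~4. Section~5 deals with genus one.

\section{Preliminaries}
\subsection{Mordell--Weil groups of fibered surfaces}

Let \(S\) be a smooth projective complex surface with a fibration \(S\to\PP^1\) whose generic fiber is \(C\). We set
\[
  \MW:=\bigl(J(K)/\mathrm{Tr}_{K/\C}(J)(\C)\bigr)\otimes\Q .
\]
Let \(\NS^0\subset \NS(S)\otimes\Q\) be the subspace of classes of degree zero on the fibers. Let \(\VV\) be the variation of Hodge structure formed by the groups \(H^1(S_t,\Q)\) of the smooth fibers. For a local system \(\WW\) on a dense open subset \(\iota:V\hookrightarrow\PP^1\), we write \(IH^1(\WW):=H^1(\PP^1,\iota_*\WW)\).

\begin{proposition}[{\cite{Sh99,Zu,CZ}}]\label{prop:MW}
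The following statements hold, compatibly with automorphisms of the fibration.
\begin{enumerate}[(1)]
\item Restriction of divisors to \(C\) induces a surjection \(\NS^0\to\MW\).
\item \(IH^1(\VV)\) has a Hodge structure of weight two that depends only on \(\VV\). Its \((2,0)\)-part is \(H^0(S,\Omega^2_S)\), and its space of rational \((1,1)\)-classes is isomorphic to \(\MW\).
\end{enumerate}
\end{proposition}

For \(s\in\PP^1\), let \(d_s(\WW)\) be the codimension of the invariants of the local monodromy of \(\WW\) at \(s\).

\begin{lemma}\label{lem:drop}
If \(\WW\) is semisimple, then \(\dim IH^1(\WW)\leq\sum_{s\in\C^\times}d_s(\WW)\).
\end{lemma}
\begin{proof}
Let \(i\) be the dimension of the space of global invariants. Both \(H^0(\PP^1,\iota_*\WW)\) and \(H^2(\PP^1,\iota_*\WW)\) have dimension \(i\), so the Euler characteristic formula gives
\[
  \dim IH^1(\WW)=\sum_{s\in\PP^1}d_s(\WW)-2(\rank\WW-i).
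\]
Each of \(d_0(\WW)\) and \(d_\infty(\WW)\) is at most \(\rank\WW-i\).
\end{proof}

In particular, \(\MW=0\) if \(J\) becomes constant over some field \(\C(t^{1/n})\).

\subsection{Nondegenerate hypersurfaces in tori}\label{sec:tori}

Let \(M=\Z^3\) be the character lattice of the torus \(T\) with coordinates \(z=(x,y,t)\), and let \(\pi:\R^3\to\R^2\) forget the last coordinate. Multiplying \(f\) by a monomial, we assume that \(0\in A\). We put
\[
  \Lambda=\Z A,\qquad \Delta=\operatorname{conv}(A),\qquad P=\pi(\Delta).
\]
The interiors of \(\Delta\) and \(P\) are denoted by \(\Delta^\circ\) and \(P^\circ\), and volumes and areas are Euclidean. We call \(\lambda\in\C^A\) \emph{generic} if its coordinates are algebraically independent over \(\Q\). The facts about nondegenerate hypersurfaces recalled below are in \cite{Kh,DK,Ba}.

We always assume that \(P\) is a polygon with an interior lattice point. For generic \(\lambda\), the coefficients of \(f\) as a polynomial in \(x,y\) are algebraically independent, so \(f\) is nondegenerate with respect to \(P\). Hence \(f=0\) defines a smooth geometrically irreducible curve \(C^\circ\subset\mathbb G_{m,K}^2\). Let \(C\) be its smooth projective model. The forms
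\begin{equation}\label{eq:one-forms}
  \operatorname{Res}\frac{x^iy^j}{f}\,\frac{dx}{x}\wedge\frac{dy}{y},\qquad (i,j)\in P^\circ\cap\Z^2,
\end{equation}
are a basis of \(H^0(C,\Omega^1_C)\), and \(C\setminus C^\circ\) has \(b:=\#(\partial P\cap\Z^2)\) geometric points. Scott's inequality \cite{Sc} and Pick's formula give
\begin{equation}\label{eq:scott}
  b\leq 2g+7,\qquad \area(P)=g+\frac b2-1\leq\frac92\,g .
\end{equation}

Any two generic points of \(\C^A\) are conjugate under \(\operatorname{Aut}(\C)\). Therefore \(r(A)=\dim\MW\) does not depend on the generic point, and we are free to choose \(\lambda\) outside any countable union of proper analytic subsets.

If \(\Lambda\) has rank two, then \(a_3\) is a rational linear function of \((a_1,a_2)\) on \(A\). Multiplying \(x\) and \(y\) by fractional powers of \(t\) makes \(C\) constant, so \(r(A)=0\). From now on we assume that \(\Lambda\) has rank three. The finite group
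\[
  G=\operatorname{Hom}(M/\Lambda,\C^\times)\subset T
\]
acts on \(T\) by translation and fixes \(f\). Its character group is \(M/\Lambda\). For a representation \(W\) of \(G\) and \(\gamma\in M/\Lambda\), we write \(W_\gamma\) for the \(\gamma\)-eigenspace in the complexification. The Galois conjugates of \(\gamma\) are the characters \(c\gamma\) with \(c\in\widehat\Z^\times\).

Let \(U\subset(\C^\times)^A\) be the dense Zariski open set on which \(f\) is nondegenerate with respect to \(\Delta\), and let \(Z=Z_\lambda\subset T\) be the surface \(f=0\). Choose a smooth projective toric compactification of \(T\) whose fan refines the normal fan of \(\Delta\) and on which \(t\) is a morphism to \(\PP^1\). The closures \(S=S_\lambda\) of the \(Z_\lambda\) form a smooth projective family \(\mathcal S\to U\) with an action of \(G\). The complement of the open subfamily \(\mathcal Z\to U\) is a relative normal crossing divisor. The forms
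\begin{equation}\label{eq:two-forms}
  \operatorname{Res}\frac{z^{\bm m}}{f}\,\frac{dx}{x}\wedge\frac{dy}{y}\wedge\frac{dt}{t},\qquad \bm m\in\Delta^\circ\cap M,
\end{equation}
are a basis of \(H^0(S,\Omega^2_S)\). Finally, we put
\[
  v=\frac{6\vol(\Delta)}{[M:\Lambda]},
\]
which is a positive integer because the vertices of \(\Delta\) lie in \(\Lambda\).

\begin{lemma}\label{lem:dimension}
We have \(\dim H^2(Z,\Q)_\gamma\leq 3v\) for every \(\gamma\in M/\Lambda\).
\end{lemma}
\begin{proof}
The affine surface \(Z\) has Euler characteristic \(6\vol(\Delta)\), and \(H^i(T,\Q)\to H^i(Z,\Q)\) is an isomorphism for \(i\leq1\) \cite{DK}. Since \(G\) acts freely, \(\sum_i(-1)^iH^i(Z,\Q)\) is \(v\) times the regular representation. The action on \(H^0\) and \(H^1\) is trivial. Hence the dimension is \(v\) for \(\gamma\neq0\) and \(v+2\) for \(\gamma=0\).
\end{proof}

\section{The Mordell--Weil Group of a Curve with Prescribed Monomials}
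\subsection{Eigenspaces in the cohomology of the surface}

We define
\[
  H:=\operatorname{Im}\bigl(H^2(S,\Q)\to H^2(Z,\Q)\bigr).
\]
This is the quotient of \(H^2(S,\Q)\) by the classes of the curves in \(S\setminus Z\), so \(H^{2,0}=H^0(S,\Omega^2_S)\). The spaces \(H\) form a variation of Hodge structure on \(U\) with a \(G\)-invariant polarization.

The next statement is a form of the fact that the Radon and Fourier transforms preserve simple objects \cite{Br}. For deformations of Fermat hypersurfaces, the irreducibility of the eigenspaces is proved by Negishi \cite[Corollary~3.11]{Ne}. We need it for every \(A\), and we give a direct proof using the fiber square of the family, in the manner of Katz \cite{Ka} and Voisin \cite{Vo}.

\begin{proposition}\label{prop:irreducible}
Every nonzero eigenspace \(H_\gamma\) is an irreducible representation of \(\pi_1(U)\).
\end{proposition}
\begin{proof}
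For a smooth variety \(X\), the subspace \(W_4H^4(X,\Q)\) is the image of the cohomology of any smooth compactification \cite[Corollaire~3.2.17]{De}. In particular, restriction to an open subset is surjective on \(W_4H^4\).

Let \(\mathcal Y=\mathcal Z\times_U\mathcal Z\). For \(\sigma\in G\), let \(\Gamma_\sigma\subset\mathcal Y\) be the graph of \(\sigma\). These are disjoint smooth subvarieties of codimension two. They are irreducible, since \(\mathcal Z\) is open in a vector bundle over \(T\). Let \(\mathcal Y^\circ\) be their complement.

Since \(0\in A\), the vectors \((z^{\bm a})_{\bm a\in A}\) and \((z'^{\bm a})_{\bm a\in A}\) are proportional only when \(z'\in Gz\). Thus for \(z'\notin Gz\) the equations \(f(z)=f(z')=0\) are two independent linear conditions on \(\lambda\). It follows that \(\mathcal Y^\circ\) is open in a vector bundle over an open subset of \(T\times T\). The group \(H^4(T\times T,\Q)\) is pure of weight eight, and hence \(W_4H^4(\mathcal Y^\circ,\Q)=0\). By the Gysin sequence, \(W_4H^4(\mathcal Y,\Q)\) is spanned by the classes \([\Gamma_\sigma]\).

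Let \(\xi\in H\otimes H\) be invariant under \(\pi_1(U)\). By semisimplicity \cite[Th\'eor\`eme~4.2.6]{De}, it lifts to an invariant class in \(H^4(S\times S,\Q)\). By the theorem of the fixed part \cite[Th\'eor\`eme~4.1.1]{De}, the lift comes from a smooth compactification of \(\mathcal S\times_U\mathcal S\). Therefore \(\xi\) is the restriction of a class in \(W_4H^4(\mathcal Y,\Q)\). As an element of
\[
  H^4(Z\times Z,\Q)=H^2(Z,\Q)\otimes H^2(Z,\Q),
\]
it is thus a linear combination of the classes \((1\otimes\sigma)\eta\), where \(\sigma\in G\) and \(\eta\) is the class of the diagonal. The \((\gamma,-\gamma)\)-components of these classes are proportional to each other. Hence the invariants in \(H_\gamma\otimes H_{-\gamma}\) have dimension at most one.

The polarization identifies \(H_{-\gamma}\) with the dual of \(H_\gamma\). So the semisimple representation \(H_\gamma\) has only scalar endomorphisms, and it is irreducible.
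\end{proof}

\subsection{Characters occurring in the Mordell--Weil group}

\begin{definition}
For \(\gamma\in M/\Lambda\), let \(O(\gamma)\subset M\) be the union of the cosets \(c\gamma\), \(c\in\widehat\Z^\times\). We say that \(\gamma\) is \emph{hollow} if \(O(\gamma)\cap\Delta^\circ=\emptyset\), and that \(\gamma\) is \emph{visible} if \(\pi(O(\gamma))\cap P^\circ\neq\emptyset\).
\end{definition}

By \eqref{eq:two-forms}, \(\gamma\) is hollow if and only if none of its Galois conjugates occurs in \(H^0(S,\Omega^2_S)\).

Let \(\Hdg\subset H\) be the space of rational \((1,1)\)-classes. On the universal cover of \(U\), a flat rational class has type \((1,1)\) either everywhere or along a proper analytic subset. We choose the generic point \(\lambda\) outside the images of these countably many proper subsets. Then \(\Hdg\) is stable under \(\pi_1(U)\).

\begin{lemma}\label{lem:hollow}
If \(\Hdg_\gamma\neq0\), then \(\gamma\) is hollow.
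\end{lemma}
\begin{proof}
Since \(\Hdg\) is a representation of \(G\) over \(\Q\), we have \(\Hdg_{c\gamma}\neq0\) for every \(c\in\widehat\Z^\times\). Proposition~\ref{prop:irreducible} gives \(\Hdg_{c\gamma}=H_{c\gamma}\). Hence \(c\gamma\) does not occur in \(H^{2,0}\).
\end{proof}

\begin{lemma}\label{lem:visible}
If \(\MW_\gamma\neq0\), then \(\gamma\) is visible.
\end{lemma}
\begin{proof}
The subgroup \(G_0\subset G\) that fixes \(t\) acts on \(C\) over \(K\), and its character group is \(\Z^2/\pi(\Lambda)\). Let \(\varepsilon\in\Q[G_0]\) be the idempotent attached to the Galois orbit of \(\gamma|_{G_0}\). It acts as the identity on \(\MW_\gamma\). If \(\gamma\) is not visible, then \(\varepsilon\) annihilates all the forms \eqref{eq:one-forms}. Hence its image in \(\operatorname{End}(J)\otimes\Q\) is zero, and \(\MW_\gamma=0\).
\end{proof}

Let \(B\subset\MW\) be the subspace spanned by the divisors of degree zero supported on \(C\setminus C^\circ\). The divisors of \(x\) and \(y\) give two independent relations among them. So if \(C\setminus C^\circ\) has \(b_0\) closed points, then
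\begin{equation}\label{eq:boundary}
  \dim B\leq b_0-3\leq b-3 .
\end{equation}

\begin{proposition}\label{prop:characters}
We have \(\dim(\MW/B)_\gamma\leq3v\) for every \(\gamma\), and \((\MW/B)_\gamma=0\) unless \(\gamma\) is hollow and visible.
\end{proposition}
\begin{proof}
A class in the kernel of \(\NS^0\to\Hdg\) is represented by a \(\Q\)-divisor supported on \(S\setminus Z\), so its image in \(\MW\) lies in \(B\). By Proposition~\ref{prop:MW}(1), \(\MW/B\) is therefore a subquotient of \(\Hdg\) as a representation of \(G\). Now apply Lemmas~\ref{lem:dimension}, \ref{lem:hollow} and~\ref{lem:visible}.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant \(\kappa\) with the following property. For every finite set \(A\subset\Z^3\) such that the curve \eqref{eq:f} with generic coefficients has genus \(g\geq1\), we have \(r(A)\leq\kappa g\).
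\end{theorem}
\begin{proof}
We may assume that \(\Lambda\) has rank three. Let \(h\) be the number of characters of \(G\) that are hollow and visible. Proposition~\ref{prop:characters} and \eqref{eq:boundary} give
\[
  r(A)\leq 3vh+b-3 .
\]
In view of \eqref{eq:scott}, the theorem follows once we know that
\begin{equation}\label{eq:main-inequality}
  vh\leq\kappa_1\area(P)
\end{equation}
for an absolute constant \(\kappa_1\). This is Proposition~\ref{prop:inequality}.
\end{proof}

Replacing \(t\) by \(t^n\) changes \(A\), but it changes neither the genus nor the coefficients. This gives a uniform bound in Kummer towers.

\begin{corollary}
For every \(n\geq1\), the Mordell--Weil rank of \(J\) over \(\C(t^{1/n})\) is at most \(\kappa g\).
\end{corollary}

\begin{remark}\label{rem:optimal}
If \(A\) consists of four affinely independent points, all coefficients can be made equal to \(\pm1\) by scaling. An example is \(y^2=x^{2g+1}+t^2+1\). This surface is rational, so \(r(A)=\dim IH^1(\VV)\). The local monodromies at \(t=\pm\sqrt{-1}\) and \(t=\infty\) have no invariants, and hence \(r(A)=6g-4g=2g\). Thus the order of growth in Theorem~\ref{thm:main} is optimal.
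\end{remark}

\section{An upper bound for the number of hollow characters}
\subsection{Linear forms of small width}

In this subsection \(\Lambda\) is any lattice in \(\R^3\), \(\Lambda^*\) is its dual, and \(\Delta\) is a three-dimensional polytope with vertices in \(\Lambda\). For \(\gamma\in(\Lambda\otimes\Q)/\Lambda\) we define \(O(\gamma)\) as before. The width of \(\Delta\) with respect to a linear form \(\ell\) is
\[
  w(\ell)=\max_\Delta\ell-\min_\Delta\ell .
\]

Choose four vertices of \(\Delta\) that span a simplex of maximal volume. After a translation by an element of \(\Lambda\) and a linear change of coordinates, they are \(0,\bm e_1,\bm e_2,\bm e_3\). We then say that \((\Lambda,\Delta)\) is \emph{normalized}. In this case \(\Z^3\subset\Lambda\) and \(\Lambda^*\subset\Z^3\), and the maximality of the volume gives \(\Delta\subset[-1,1]^3\). Therefore
\begin{equation}\label{eq:width}
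  \|\ell\|_\infty\leq w(\ell)\leq6\|\ell\|_\infty .
\end{equation}

The following proposition is related to the finiteness theorems of Lawrence \cite{La} for subgroups of a torus and of Nill and Ziegler \cite{NZ} for polytopes without interior lattice points. Here the subgroup is replaced by a Galois orbit, and we also have to control the direction of the linear form.

\begin{proposition}\label{prop:small-width}
There is an absolute integer constant \(R\) with the following property. Let \(\Lambda,\Delta,\gamma\) be as above, and let \(\bm e\in\R^3\). Suppose that
\[
  O(\gamma)\cap\Delta^\circ=\emptyset,\qquad (O(\gamma)+\R\bm e)\cap\Delta^\circ\neq\emptyset .
\]
Then there is \(\ell\in\Lambda^*\) such that \(\ell(\gamma)=0\) in \(\Q/\Z\), \(\ell(\bm e)\neq0\), and \(w(\ell)\leq R\).
\end{proposition}
\begin{proof}
Suppose not. For every \(i\geq1\), choose a normalized counterexample \((\Lambda_i,\Delta_i,\gamma_i,\bm e^{(i)})\) for \(R=i\). Write \(O_i=O(\gamma_i)\) and
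\[
  \Gamma_i=\{\ell\in\Lambda_i^*\mid \ell(\gamma_i)=0\text{ in }\Q/\Z\}\subset\Z^3 .
\]
We pass to subsequences without changing notation. By a diagonal argument, each \(\ell\in\Z^3\) lies either in \(\Gamma_i\) for all large \(i\) or in \(\Gamma_i\) for only finitely many \(i\). The forms of the first kind make up a subgroup \(\Gamma\subset\Z^3\). Let \(\ell_1,\ldots,\ell_k\) be a basis of \(\Gamma\), where \(k=0\) is allowed, and consider the surjection
\[
  L=(\ell_1,\ldots,\ell_k):\R^3\longrightarrow\R^k .
\]
For large \(i\), the map \(L\) sends \(\Lambda_i\) and \(O_i\) into \(\Z^k\). By \eqref{eq:width} the widths of the \(\ell_j\) are bounded independently of \(i\). Since we chose counterexamples, \(L(\bm e^{(i)})=0\) for large \(i\).

By the second hypothesis, there is \(\bm m_i\in O_i\) such that the line \(\bm m_i+\R\bm e^{(i)}\) meets \(\Delta_i^\circ\). Hence \(L(\bm m_i)\) is an interior lattice point of \(L(\Delta_i)\). The \(L(\Delta_i)\) are lattice polytopes in a fixed bounded set, so we may assume that \(L(\Delta_i)=Q\) and \(L(\bm m_i)=\bm q\) do not depend on \(i\). We may also assume that \(\Delta_i\) converges in the Hausdorff metric to a convex body \(\Delta_\infty\). It contains the standard simplex and satisfies \(L(\Delta_\infty)=Q\). As \(\bm q\) is interior to \(Q\), there is a point \(\bm p\in\Delta_\infty^\circ\) with \(L(\bm p)=\bm q\). Some open ball \(\mathcal B\) around \(\bm p\) is contained in \(\Delta_i^\circ\) for all large \(i\). We show that \(O_i\) meets \(\mathcal B\), which contradicts the first hypothesis.

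Let \(\mu_i\) be the uniform probability measure on the finite set \(O_i/\Z^3\subset\R^3/\Z^3\). We may assume that \(\mu_i\) converges weakly to a measure \(\mu\). The Fourier coefficient \(\widehat\mu_i(\ell)\) vanishes for \(\ell\notin\Lambda_i^*\). For \(\ell\in\Lambda_i^*\), it is the average of the primitive \(d_i\)-th roots of unity, where \(d_i\) is the order of \(\ell(\gamma_i)\). Thus
\[
  |\widehat\mu_i(\ell)|\leq 1/\varphi(d_i).
\]
Suppose that \(\ell\notin\Gamma\otimes\Q\). Then for each fixed \(d\geq1\) we have \(d\ell\notin\Gamma_i\) for large \(i\). So \(d_i\to\infty\) along the indices with \(\ell\in\Lambda_i^*\), and \(\widehat\mu(\ell)=0\). It follows that \(\mu\) is invariant under the subtorus \(T_0\) which is the image of \(\ker L\).

The fibers of the induced map \(\overline L:\R^3/\Z^3\to\R^k/L(\Z^3)\) are the cosets of \(T_0\). The measure \(\overline L_*\mu_i\) is supported on the finite group \(D=\Z^k/L(\Z^3)\). The maps \(\bm m\mapsto c\bm m+\bm n\), with \(c\in\widehat\Z^\times\) and \(\bm n\in\Lambda_i\), act transitively on \(O_i/\Z^3\) and induce permutations of \(D\). Hence \(\overline L_*\mu_i\) is uniform on its support, which contains the class of \(\bm q\). The closed set \(\bm p+T_0\) therefore has \(\mu_i\)-measure at least \(1/\#D\), and the same holds for \(\mu\).

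By invariance, the restriction of \(\mu\) to \(\bm p+T_0\) is a positive multiple of the translated Haar measure. So the image of \(\mathcal B\) has positive measure for \(\mu\), and hence for \(\mu_i\) when \(i\) is large. Since \(O_i\) is stable under \(\Z^3\), it meets \(\mathcal B\).
\end{proof}

This proof does not give a value for \(R\), and so we do not obtain a value for \(\kappa\).

\subsection{Proof of the inequality \eqref{eq:main-inequality}}

We return to the notation of \S\ref{sec:tori}.

\begin{proposition}\label{prop:inequality}
The number \(h\) of hollow and visible characters satisfies
\[
  vh\leq 6R(2R+1)^3\area(P).
\]
\end{proposition}
\begin{proof}
Let \(\bm e=(0,0,1)\), and let \(\mathcal L\) be the set of \(\ell\in\Lambda^*\) with \(\ell(\bm e)\neq0\) and \(w(\ell)\leq R\). Applying \eqref{eq:width} in normalized coordinates, we see that \(\#\mathcal L\leq(2R+1)^3\). Since \(\pi(\Delta^\circ)=P^\circ\), a hollow and visible character satisfies the hypotheses of Proposition~\ref{prop:small-width}. Hence it lies in the kernel of \(\ell:M/\Lambda\to\Q/\Z\) for some \(\ell\in\mathcal L\).

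Fix \(\ell\in\mathcal L\), and let \(d\) be the order of the image of this homomorphism. Its kernel has \([M:\Lambda]/d\) elements. Moreover, \(d\ell(\bm e)\) is a nonzero integer, so \(|\ell(\bm e)|\geq1/d\). Every chord of \(\Delta\) parallel to \(\bm e\) therefore has length at most \(Rd\), and \(\vol(\Delta)\leq Rd\area(P)\). We obtain
\[
  v\cdot\frac{[M:\Lambda]}{d}=\frac{6\vol(\Delta)}{d}\leq6R\area(P).
\]
Summing over \(\ell\in\mathcal L\) gives the assertion.
\end{proof}

\section{Specialization to Genus One}
\subsection{Symmetries of the Weierstrass Model}\label{sec:weierstrass}

Let \(g=1\), and write \(J\) as
\[
  Y^2=X^3+p(t)X+q(t),\qquad p,q\in\C[t^{\pm1}],
\]
with an equation that is minimal at every point of \(\C^\times\). Such an equation is unique up to \((p,q)\mapsto(u^4p,u^6q)\) with \(u\in\C[t^{\pm1}]^\times\). Let \(\ord\) and \(\deg\) denote the lowest and the highest exponent. We put
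\[
  v_0=\min\Bigl(\frac{\ord p}{4},\frac{\ord q}{6}\Bigr),\qquad
  v_\infty=\max\Bigl(\frac{\deg p}{4},\frac{\deg q}{6}\Bigr),
\]
omitting \(p\) or \(q\) if it is zero. If \(v_0=v_\infty\), then \(J\) is constant over \(\C(t^{1/12})\) and \(r(A)=0\). So we assume that \(v_0<v_\infty\). Then
\[
  \widetilde G=\{(\zeta,u)\in(\C^\times)^2\mid p(\zeta t)=u^4p(t),\ q(\zeta t)=u^6q(t)\}
\]
is finite, because its elements satisfy \(\zeta^{12v_0}=u^{12}=\zeta^{12v_\infty}\). It acts on the elliptic surface \(\mathcal E\) of \(J\) by \((t,X,Y)\mapsto(\zeta t,u^2X,u^3Y)\).

An element of \(G\) induces an automorphism of \(J\) over some \(t\mapsto\zeta t\). By the uniqueness of the equation it has the form above with \(u\in\C[t^{\pm1}]^\times\), and comparing degrees shows that \(u\) is constant. This defines a homomorphism \(G\to\widetilde G\). We call a character of \(\widetilde G\) \emph{hollow} if none of its Galois conjugates occurs in \(H^0(\mathcal E,\Omega^2_{\mathcal E})\).

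\begin{lemma}\label{lem:plus-six}
We have \(r(A)\leq6+\sum_\chi\dim IH^1(\VV)_\chi\), where \(\chi\) runs over the hollow characters of \(\widetilde G\).
\end{lemma}
\begin{proof}
The fibrations \(S\) and \(\mathcal E\) have the same variation \(\VV\). By Proposition~\ref{prop:MW}(2), their spaces of holomorphic \(2\)-forms are isomorphic representations of \(G\). Hence a character of \(\widetilde G\) is hollow if its pullback to \(G\) is hollow. The lemma now follows from Propositions~\ref{prop:characters} and~\ref{prop:MW}(2), since \(\dim B\leq6\) by \eqref{eq:scott} and \eqref{eq:boundary}.
\end{proof}

Let \(N\) be the order of the image of \(\zeta:\widetilde G\to\C^\times\). Its kernel consists of the \((1,u)\) with \(u^m=1\), where
\[
  m=2\ \text{ if } pq\neq0,\qquad m=4\ \text{ if } q=0,\qquad m=6\ \text{ if } p=0 .
\]
Choose an integer \(\nu\) such that \(u^m=\zeta^\nu\) on \(\widetilde G\). We take \(\nu=\ord p\) if \(m=4\) and \(\nu=\ord q\) if \(m=6\). Consider the open interval
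\[
  I=\Bigl(\frac{v_0-\nu/m}{N},\ \frac{v_\infty-\nu/m}{N}\Bigr),
\]
and let \(|I|\) be its length.

If \(m=2\), then \(p=t^{2\nu}p_0(t^N)\) and \(q=t^{3\nu}q_0(t^N)\) for Laurent polynomials \(p_0,q_0\). The closure of \(I\) is the convex hull of the numbers \(i/4\) and \(j/6\), where \(i\) and \(j\) run over the exponents of \(p_0\) and \(q_0\). If \(m=4\) or \(6\), then the nonzero one of \(p,q\) is \(t^\nu\) times a polynomial in \(t^N\), of degree \(e\geq1\) say, and \(I=(0,e/m)\).

\begin{definition}
We say that \(\alpha\in\Q/\Z\) \emph{avoids} \(I\) if \(c\alpha\notin I+\Z\) for every \(c\in\widehat\Z^\times\) with \(c\equiv1\bmod m\). Let \(n_m(I)\) be the number of such \(\alpha\).
\end{definition}

\begin{proposition}\label{prop:interval}
We have \(r(A)\leq 6+12\,|I|\,n_m(I)\).
\end{proposition}
\begin{proof}
The group \(\widetilde G\) acts on the form \(t^{k-1}dt\wedge dX/Y\) through the character \(\chi_k=\zeta^ku^{-1}\). Passing to minimal equations at \(0\) and \(\infty\), we see that this form is holomorphic on \(\mathcal E\) if and only if \(v_0<k<v_\infty\). Put \(\alpha_k=(k-\nu/m)/N\). The character \(\chi_k\) and the class of \(\alpha_k\) in \(\Q/\Z\) both depend exactly on \(k\bmod N\). Thus \(\chi_k\) occurs in \(H^0(\mathcal E,\Omega^2_{\mathcal E})\) whenever \(\alpha_k\in I+\Z\). For an integer \(c\equiv1\bmod m\) we have
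\[
  \chi_k^c=\chi_{k'},\qquad k'=ck-\nu(c-1)/m,\qquad \alpha_{k'}=c\alpha_k .
\]
Hence, if \(\chi_k\) is hollow, then \(\alpha_k\) avoids \(I\). So at most \(n_m(I)\) of the characters \(\chi_k\) are hollow.

The element \((1,u)\) acts on the fibers of \(\VV\) with eigenvalues \(u^{\pm1}\). Therefore the characters that occur in \(IH^1(\VV)\) are among the \(\chi_k^{\pm1}\). For such a character \(\chi\), we have \(IH^1(\VV)_\chi=IH^1(\WW_\chi)\), where \(\WW_\chi\) is the \(\chi\)-eigensheaf of the direct image of \(\VV\otimes\C\) under \(t\mapsto s=t^N\). It is semisimple. Locally on \(\C^\times\) it is isomorphic to \(\VV\otimes\C\) if \(m=2\), and to a summand of rank one otherwise.

Let \(m=2\). Then \(d_t(\VV)\) is at most the order of vanishing of \(4p^3+27q^2\) at \(t\), and this Laurent polynomial has at most \(12(v_\infty-v_0)\) zeros in \(\C^\times\), counted with multiplicity. Lemma~\ref{lem:drop} gives \(\dim IH^1(\WW_\chi)\leq12|I|\). In this case each \(\chi_k^{-1}\) is again of the form \(\chi_{k'}\).

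Let \(m=4\) or \(6\). Then \(\WW_\chi\) has rank one and at most \(e=m|I|\) singular points in \(\C^\times\). Hence \(\chi_k\) and \(\chi_k^{-1}\) together contribute at most \(2m|I|\leq12|I|\). In both cases the assertion follows from Lemma~\ref{lem:plus-six}.
\end{proof}

\subsection{Galois Orbits Avoiding an Interval}

\begin{proposition}\label{prop:count}
We have \(12\,|I|\,n_m(I)\leq48\) in each of the following cases.
\begin{enumerate}[(1)]
\item \(m=2\), the endpoints of \(I\) lie in \(\frac14\Z\cup\frac16\Z\), and \(|I|\geq1/6\).
\item \(m=4\) or \(6\), and \(I=(0,e/m)\) with an integer \(e\geq2\).
\end{enumerate}
\end{proposition}
\begin{proof}
If \(|I|>1\), then \(n_m(I)=0\), so we assume that \(|I|\leq1\). Let \(\alpha\) avoid \(I\), and let \(d\) be its order.

(1) The conjugates \(c\alpha\) are all the elements of order \(d\). The number \(n_2(I)\) does not change if we replace \(I\) by \(-I\) or by \(I+1/2\).

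Suppose first that the closure of \(I\) meets \(\frac12\Z\). By these symmetries we may assume that \(I\supset(0,w)\) with \(w\geq\max(1/6,|I|/2)\). Then \(d\leq1/w\). If \(|I|\leq1/3\), we get \(d\leq6\) and \(n_2(I)\leq12\). If \(1/3<|I|\leq2/3\), then \(|I|\geq5/12\), so \(d\leq4\) and \(n_2(I)\leq6\). If \(|I|>2/3\), we get \(d\leq2\) and \(n_2(I)\leq2\). The inequality holds in each case.

Otherwise we may assume that \(I=(1/6,1/3)\). Then no integer prime to \(d\) lies in \((d/6,d/3)\). For odd \(d\geq5\), this interval contains a power of \(2\). If \(d\equiv2\bmod4\), then \(\alpha+1/2\) has odd order \(d/2\) and also avoids \(I\), because \(I+1/2\equiv-I\bmod\Z\). If \(d\equiv0\bmod8\) and \(d>12\), the interval contains \(d/4+1\). If \(d\equiv4\bmod8\) and \(d>24\), it contains \(d/4+2\). Hence
\[
  d\in\{1,2,3,4,6,8,12,20\},
\]
and \(n_2(I)\leq24\), as required.

(2) Let \(m=6\), so that \(I\supset(0,1/3)\). If \(1/d\) is one of the \(c\alpha\), then \(d\leq3\). Otherwise \(3\) divides \(d\), and the \(c\alpha\) are the reduced fractions \(j/d\) with \(j\equiv2\bmod3\). If \(d\) is odd, then \(j=2\) shows that \(d=3\). If \(d=6d'\), choose \(i\in\{1,-1,-2,-3,-4,-6\}\) such that \(j=d'+i\equiv5\bmod6\). This \(j\) is prime to \(d\), and \(0<j<d/3\) when \(d'>6\). The values \(d=18,24,36\) are excluded by \(j=5\). The remaining orbits are
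\[
  \{0\},\ \bigl\{\tfrac12\bigr\},\ \bigl\{\tfrac23\bigr\},\ \bigl\{\tfrac56\bigr\},\ \bigl\{\tfrac13\bigr\},\ \bigl\{\tfrac5{12},\tfrac{11}{12}\bigr\},\ \bigl\{\tfrac{11}{30},\tfrac{17}{30},\tfrac{23}{30},\tfrac{29}{30}\bigr\};
\]
an equivalent list appears in \cite{He}. Thus \(n_6(I)\leq11\) for \(e=2\). For \(e\geq3\) only the first four orbits are possible, so \(n_6(I)\leq4\).

Let \(m=4\), so that \(I\supset(0,1/2)\). If \(1/d\) is one of the \(c\alpha\), then \(d\leq2\). Otherwise \(d=4d'\), and the \(c\alpha\) are the reduced fractions \(j/d\) with \(j\equiv3\bmod4\). Even \(d'\) is excluded by \(j=2d'-1\), and odd \(d'\geq5\) by \(j=d'-2\) or \(j=d'-4\). The remaining orbits are
\[
  \{0\},\ \bigl\{\tfrac34\bigr\},\ \bigl\{\tfrac12\bigr\},\ \bigl\{\tfrac7{12},\tfrac{11}{12}\bigr\}.
\]
Hence \(n_4(I)\leq5\) for \(e=2\), and \(n_4(I)\leq2\) for \(e\geq3\).
\end{proof}

\subsection{The Maximal Rank in Genus One}

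The intervals not covered by Proposition~\ref{prop:count} correspond to Delsarte surfaces, whose ranks are known.

\begin{proposition}[{\cite{Sh86,Sh92}, \cite[Theorem~1.2 and \S6]{He}}]\label{prop:delsarte}
Let \(c_1,c_2\in\C^\times\) and \(i,j\in\Z\). Nonconstant elliptic curves over \(K\) of the forms
\begin{align}
  Y^2&=X^3+c_1t^iX+c_2t^j, \label{eq:type56}\\
  Y^2&=X^3+c_1t^i+c_2t^j, \label{eq:type68}\\
  Y^2&=X^3+(c_1t^i+c_2t^j)X \label{eq:type24}
\end{align}
have rank at most \(56\), \(68\) and \(24\), respectively. The curves \eqref{eq:delsarte} have ranks \(56\) and \(68\).
\end{proposition}

\begin{theorem}\label{thm:genus-one}
Let \(A\subset\Z^3\) be a finite set such that the curve \eqref{eq:f} with generic coefficients has genus one. Then \(r(A)\leq54\) unless \(J\) has an equation of the form \eqref{eq:type56} or \eqref{eq:type68}. Consequently, the maximum of \(r(A)\) over all such \(A\) is \(68\), and the maximum over those with nonconstant \(j\)-invariant is \(56\).
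\end{theorem}
\begin{proof}
The assertions are invariant under \(\operatorname{Aut}(\C)\), so we may use the generic point chosen in \S3.2. Suppose that \(r(A)>54\). Then \(\Lambda\) has rank three and \(v_0<v_\infty\). By Propositions~\ref{prop:interval} and~\ref{prop:count}, either \(m=2\) and \(|I|=1/12\), or \(m\in\{4,6\}\) and \(e=1\).

In the first case, the closure of \(I\) contains at most one point of \(\frac14\Z\) and at most one point of \(\frac16\Z\). Hence \(p\) and \(q\) are monomials, and \(J\) has the form \eqref{eq:type56}. In the second case \(J\) has the form \eqref{eq:type68} or \eqref{eq:type24}, and the latter has rank at most \(24\). This proves the first assertion.

The upper bounds now follow from Proposition~\ref{prop:delsarte}, since \eqref{eq:type68} has \(j\)-invariant \(0\). They are attained by the sets of monomials of \eqref{eq:delsarte}, whose coefficients can be normalized as in Remark~\ref{rem:optimal}.
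\end{proof}

\begin{example}[{cf.\ \cite{Ku}}]\label{ex:kuwata}
Consider the six monomials \(y^2,x^3,x,1,t^n,t^{-n}\). After scaling, the curve is \eqref{eq:kuwata}. Here
\[
  m=2,\qquad N=n,\qquad \nu=0,\qquad I=(-1/6,1/6),
\]
and \(\chi_k\) is hollow exactly when \(\alpha_k=k/n\) has order \(d\in\{2,3,4,5,6\}\). The set \(C\setminus C^\circ\) has three closed points, so \(B=0\) by \eqref{eq:boundary}. The sum of the spaces \(IH^1(\VV)_\chi\) over the hollow characters is defined over \(\Q\) and has no \((2,0)\)-part. By Propositions~\ref{prop:MW}(2) and~\ref{prop:characters}, it is equal to \(\MW\otimes\C\).

Over the line with coordinate \(s=t^n\), the curve has four fibers of type \(\mathrm I_1\), and fibers of type \(\mathrm{II}^*\) at \(0\) and \(\infty\), where the monodromy has eigenvalues \(e^{\pm2\pi\sqrt{-1}/6}\). The formula in the proof of Lemma~\ref{lem:drop} gives Table~\ref{tab:kuwata}. The rank is the sum of the entries of the last row over the \(d\) that divide \(n\). In particular, it is \(40\) if \(60\) divides \(n\).
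\begin{table}[htbp]
  \centering
  \(
  \begin{array}{c|ccccc}
    d & 2&3&4&5&6\\\hline
    \text{number of characters} & 1&2&2&4&2\\
    \dim IH^1(\VV)_\chi & 4&4&4&4&2\\\hline
    \text{contribution to the rank} & 4&8&8&16&4
  \end{array}
  \)
  \caption{Hollow characters for the curve \eqref{eq:kuwata}.}
  \label{tab:kuwata}
\end{table}
\end{example}

\begin{remark}
Every curve over \(\C(t)\) has a model of the form \eqref{eq:f} for some \(A\) and some coefficients. By Theorem~\ref{thm:genus-one}, an elliptic curve of rank greater than \(68\), such as the one in \cite{LZ}, is not the Jacobian of any such model with generic coefficients. By Theorem~\ref{thm:main}, the same holds for all but finitely many members of any sequence of Jacobians of fixed dimension whose ranks tend to infinity.
\end{remark}

\end{document}
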